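\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}{Definition}
\newtheorem*{known}{Theorem}
\def\CC{\mathbb C}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\CP{\mathbb{CP}}
\def\I{\mathbf i}
\def\Rm{\mathcal R}
\def\rad{\varrho}
\def\eps{\varepsilon}

\begin{document}

\title{Desingularizations of K\"ahler-Einstein Orbifolds\\ by Instantons of Either Orientation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
LeBrun and Ozuch proved that smooth positive Einstein $4$-manifolds converging to a singular Hermitian, Einstein orbifold are eventually K\"ahler-Einstein, provided that all their bubbles are anti-self-dual. The limit is then on the list of Odaka, Spotti, and Sun. We show that the proviso cannot be deleted: a K\"ahler-Einstein orbifold $(\CP_1\times\CP_1)/\ZZ_8$ that is not on this list is a limit of smooth Einstein manifolds. We then let the orientation of the bubbles vary from one singular point to another. For a class of limits that includes all locally symmetric ones with a Killing field, we prove that the approximating metrics are K\"ahler-Einstein up to a double cover, and that our example is the only addition to the list. The main step is an obstruction caused by the interaction of oppositely oriented bubbles. Together with the order-two case of the Bando-Kasue-Nakajima conjecture, it implies that every Einstein manifold near $(\CP_1\times\CP_1)/\ZZ_2$ is K\"ahler-Einstein, with no hypothesis on the bubbles.
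\end{abstract}

\section{Introduction}

Let $g_i$ be Einstein metrics on a compact oriented $4$-manifold $M$, with fixed Einstein constant $\lambda>0$ and volume bounded below. By work of Anderson \cite{and} and Bando-Kasue-Nakajima \cite{bando,bkn}, a subsequence converges in the Gromov-Hausdorff sense to an Einstein orbifold $(X,g_\infty)$ with isolated singularities. Rescaling near a singular point produces a finite tree of non-flat Ricci-flat ALE orbifolds, called {\em bubbles}. When the $g_i$ are K\"ahler-Einstein, the possible limits were determined by Odaka-Spotti-Sun \cite{oss}. We will call an orbifold {\sf listed} if it is isometric to one of these limits. Their singularities are of {\sf type T}, meaning that each is a rational double point or a cyclic quotient $\frac1{\ell m^2}(1,\ell mn-1)$ with $\gcd(m,n)=1$.

LeBrun and Ozuch call a sequence {\sf admissible} if all of its bubbles satisfy $W^+\equiv0$. With a Hermitian orbifold oriented by its complex structure, as it always will be here, their main result is the following.

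\begin{known}[LeBrun-Ozuch \cite{lo}]
If an admissible sequence $(M,g_i)$ converges to a singular Hermitian, Einstein orbifold with $\lambda>0$, then $g_i$ is K\"ahler-Einstein for all $i\gg0$, and the limit is listed.
\end{known}

They raise the possibility that the K\"ahler-Einstein limits of {\em arbitrary} Einstein sequences are also listed, and point to the missing classification of Ricci-flat ALE spaces as the obstacle. Our first result shows that this statement is false, even for the ALE spaces that are already known.

\begin{main}\label{alpha}
Let $Z$ be the quotient of $\CP_1\times\CP_1$, with its product Einstein metric, by the group $\ZZ_8$ generated by
$$(z_1,z_2)\longmapsto(z_2,\I z_1),\qquad \I=\sqrt{-1}.$$
The K\"ahler-Einstein orbifold $Z$ has two singularities that are not of {\sf type T}, and is not listed. Nevertheless, it is the Gromov-Hausdorff limit of a sequence of Einstein metrics on a smooth compact $4$-manifold. None of these metrics is K\"ahler for either orientation.
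\end{main}

The manifolds in question are quotients of del Pezzo surfaces by free anti-holomorphic involutions, a type of Einstein manifold considered in \cite{lebdet}. Their bubbles are all {\em self-dual} for the complex orientation of $Z$. This suggests allowing both orientations.

\begin{defn}
A singular point of the limit is {\sf positive} if all the bubbles at that point satisfy $W^+\equiv0$, and {\sf negative} if they all satisfy $W^-\equiv0$. The sequence is {\sf semi-admissible} if, along every subsequence with a bubble tree, each singular point is positive or negative.
\end{defn}

Write $\Rm^\pm=W^\pm+\frac s{12}$ for the two blocks of the curvature operator. We say that a quotient $(\CP_1\times\CP_1)/G$ by holomorphic isometries is of {\sf cyclic type} if the subgroup $G_0\subset G$ that does not interchange the factors is cyclic. Every quotient with isolated singularities and a non-zero Killing field is of this type, and so is $Z$.

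\begin{main}\label{beta}
Let $(X,g_\infty)$ be a compact Hermitian, Einstein orbifold with $\lambda>0$ and at least one singular point, and let $(M,g_i)$ be a semi-admissible sequence converging to it. Suppose that either
\begin{enumerate}[\rm (i)]
\item every singular point $p$ is positive or has $\det\Rm^-(p)\neq0$; or
\item $X$ is a quotient of $\CP_1\times\CP_1$ of cyclic type.
\end{enumerate}
Then, for all $i\gg0$, either $(M,g_i)$ or a double cover of it is K\"ahler-Einstein for one of its orientations. Moreover, $X$ is either listed or isometric to $Z$.
\end{main}

By Theorem \ref{alpha}, neither the double cover nor the exception $Z$ can be omitted. Case (i) contains the LeBrun-Ozuch theorem and covers every quotient of $\CP_2$. It follows by combining their theorem with the obstruction $\det\Rm^\pm(p)=0$ of Biquard \cite{biq1} and Ozuch \cite{ozu2}. The new content is in case (ii). There both $\Rm^+$ and $\Rm^-$ have rank one, so this obstruction vanishes for both orientations, as does the condition on the kernel found in \cite{biq2,ozu3}. For example, the diagonal quotient $(\CP_1\times\CP_1)/\ZZ_k$ has two singularities that can be filled in by anti-self-dual instantons and two that can be filled in by self-dual ones. Theorem \ref{beta} shows that, for $k\neq1,2,4$, it is still not the limit of any semi-admissible sequence.

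The reason is that a negative bubble creates a pole of $W^+$, whose effect is felt at the positive points and has a definite sign. An interaction of this kind between Eguchi-Hanson metrics on a flat orbifold was discovered by Brendle and Kapouleas \cite{bk}. We will detect it using only the differential equations satisfied by $W^\pm$, without constructing approximate metrics.

A recent preprint \cite{two} proves that every Ricci-flat ALE $4$-manifold asymptotic to $\RR^4/\{\pm1\}$ is an Eguchi-Hanson space. This result, which we use nowhere else, removes all hypotheses on the bubbles in the following cases.

\begin{main}\label{gamma}
Let $X$ be the diagonal quotient $(\CP_1\times\CP_1)/\ZZ_2$, or any compact singular Hermitian, Einstein orbifold with $\lambda>0$ whose singularities are all modeled on $\RR^4/\{\pm1\}$ and have $\det\Rm^-\neq0$. Then every smooth compact Einstein $4$-manifold with constant $\lambda$ that is sufficiently Gromov-Hausdorff close to $X$ is K\"ahler-Einstein.
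\end{main}

In view of Theorem \ref{alpha}, the natural conjecture is that any sequence converging to a singular Hermitian, Einstein orbifold with $\lambda>0$ is eventually {\em locally} K\"ahler. We do not prove this in general. We do not treat bubbles that fail to be half-conformally-flat, trees that contain both orientations, or negative points with $\det\Rm^-=0$ outside case (ii).

Theorem \ref{alpha} is proved in \S\ref{unlisted}. Sections \ref{necks} and \ref{wu} contain the general estimates, \S\S\ref{linear}--\ref{interaction} exclude bubbles of mixed orientation, and \S\ref{conclusion} completes the proofs. Throughout, $\lambda=1$ and $\Delta=-\nabla^*\nabla$.

\section{An Unlisted Limit}\label{unlisted}

The generator of $\ZZ_8$ acts at $(0,0)$ with eigenvalues $\pm e^{\pi\I/4}$, and at $(\infty,\infty)$ with their inverses. These points give two singularities $\frac18(1,5)$ of $Z$. The only other singularity is an $A_3$ point, coming from $(0,\infty)$. The cyclic singularities of type T and order $8$ are $\frac18(1,3)$ and $\frac18(1,7)$, so $\frac18(1,5)$ is not of type T. Since the generator interchanges the factors, the only parallel complex structures on $Z$ are $\pm J$. Hence $Z$ is not listed.

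We will obtain $Z$ as a quotient of the listed orbifold
$$X_0=(\CP_1\times\CP_1)/\langle(z_1,z_2)\mapsto(\I z_1,\I z_2)\rangle ,$$
by smoothing $X_0$ as in \cite{oss}, but compatibly with a real structure.

Trivialize the anti-canonical bundle on $(\CC^*)^2$ by $z_1\partial_1\wedge z_2\partial_2$. The invariant sections of $K^{-n}$ are then spanned by the $z_1^az_2^b$ with $|a|,|b|\leq n$ and $4\,|\,(a+b)$. The anti-canonical ring of $X_0$ is therefore generated by
$$x_0=\xi,\qquad x_1=\xi^{-1},\qquad x_2=1,\qquad\text{where }\xi=z_1/z_2,$$
in degree one, and by $(z_1z_2)^{\pm2}$ in degree two. After a linear change of the last two generators, $X_0$ is the fiber $t=0$ of the family $X_t\subset\mathbb P(1,1,1,2,2)$ given by
$$x_0x_1-x_2^2=tz,\qquad w^2+z^2+x_2^4+t(x_0^4+x_1^4)=0 .$$
This is a flat family of complete intersections, with $K^{-1}=\mathcal O(1)$.

\begin{lem}
For $0<|t|<\frac13$, $X_t$ is a smooth del Pezzo surface of degree two. For $0<t<\frac13$, complex conjugation $c$ acts freely on $X_t$.
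\end{lem}
\begin{proof}
Set $q=x_0x_1-x_2^2$. Eliminating $z$ exhibits $X_t$ as the double plane $t^2w^2+Q=0$, where
$$Q=q^2+t^2x_2^4+t^3(x_0^4+x_1^4).$$
At a singular point of the quartic $Q=0$ we would have
$$qx_1=-2t^3x_0^3,\qquad qx_0=-2t^3x_1^3,\qquad qx_2=t^2x_2^3 .$$
If $x_0x_1=0$, these force $x_0=x_1=x_2=0$. Otherwise $q=\pm2t^3x_0x_1$. This gives $2t^3=\pm1$ if $x_2=0$, and $2t(1+t^2)=\pm1$ if $x_2\neq0$, and both are impossible for $|t|<\frac13$. Finally, $t^2w^2+Q$ is positive definite for $t>0$, so $X_t$ has no real points.
\end{proof}

For these $t$, the surface $X_t$ has a K\"ahler-Einstein metric $g_t$ \cite{tian}. It is unique because the automorphism group is finite \cite{bm}. For $t>0$ it is thus invariant under $c$, and under the automorphism $\tau$ that multiplies $x_0$ by $\I$ and $x_1$ by $-\I$. Notice that $c\tau c=\tau^{-1}$.

We now use \cite[Theorem 1.1]{lwx}: if the central fiber of a $\mathbb Q$-Gorenstein smoothing of a Fano variety is K-polystable, and the nearby smooth fibers are K\"ahler-Einstein, then these converge in the Gromov-Hausdorff sense to the central fiber with its K\"ahler-Einstein metric. The orbifold $X_0$ is K\"ahler-Einstein, hence K-polystable \cite{berman}. So $(X_t,g_t)$ converges to $X_0$ with the quotient metric. The metrics and complex structures converge smoothly away from the singular points.

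\begin{proof}[Proof of Theorem \ref{alpha}]
Along a sequence $t\searrow0$, the maps $c$ and $\tau$ converge to isometries $c_\infty$ and $\tau_\infty$ of $X_0$, and $X_t/c\to X_0/c_\infty$. The involution $c_\infty$ is anti-holomorphic, and it fixes no regular point. Otherwise $c$ would move some point of $X_t$ by less than the injectivity radius there, and would fix the midpoint of the resulting short geodesic.

An $L^2$-orthonormal basis of the $3$-dimensional space $H^0(X_t,K^{-1})$ is uniformly bounded, by Moser iteration. It therefore subconverges to an orthonormal basis of $H^0(X_0,K^{-1})=\langle x_0,x_1,x_2\rangle$. Thus $\tau_\infty$, like $\tau$, acts with order four on the projectivization of this space. It consequently acts with order four on the conic $x_0x_1=x_2^2$, which is parameterized by $\xi$.

Isometries of $X_0$ lift to isometries of $\CP_1\times\CP_1$ that normalize $\ZZ_4$. The holomorphic ones have the form
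$$(az_1,bz_2),\quad(a/z_1,b/z_2),\quad(az_2,bz_1),\quad\text{or}\quad(a/z_2,b/z_1),\qquad|a|=|b|=1,$$
and the anti-holomorphic ones are obtained by replacing $z_j$ with $\bar z_j$. Hence $\tau_\infty$ acts by $\xi\mapsto k\xi$ or $k/\xi$, and its order forces $\xi\mapsto\pm\I\xi$. Since $c_\infty$ conjugates this map to its inverse, $c_\infty$ acts by $\xi\mapsto k\bar\xi$ rather than $k/\bar\xi$. So it lifts to $(a\bar z_1,b\bar z_2)$ or to
$$\tilde c(z_1,z_2)=(a/\bar z_2,\;b/\bar z_1).$$
The first map fixes a surface, and is excluded. The square of the second is multiplication by $ab$, so $(ab)^4=1$. If $ab=\pm1$, we may change the lift so that $ab=1$, and then $\tilde c$ also fixes a surface. Hence $ab=\pm\I$.

In the coordinates $\zeta_1=z_1$, $\zeta_2=a/\bar z_2$, which reverse the orientation of the second factor,
$$\tilde c(\zeta_1,\zeta_2)=(\zeta_2,\pm\I\zeta_1).$$
The two signs are conjugate under $\zeta_j\mapsto1/\zeta_j$, and $\tilde c^{\,2}$ generates $\ZZ_4$. Thus $X_0/c_\infty$ is isometric to $Z$.

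The Einstein manifolds $X_t/c$ are mutually diffeomorphic and have fundamental group $\ZZ_2$. Since positive K\"ahler-Einstein manifolds are simply connected, none of them is K\"ahler.
\end{proof}

The bubbles of this sequence are locally K\"ahler for the orientation of $X_t$, which is opposite to that of $Z$. So the sequence is semi-admissible, and all three singular points of $Z$ are negative.

\section{Bubbles and Necks}\label{necks}

From now on we pass to subsequences freely, and $C$ denotes constants independent of $i$. Each statement has a mirror image, obtained by reversing the orientation, and we will use both.

We recall some standard facts \cite{and,bando,bkn,ozu1}. The Sobolev constants of the $g_i$ are uniformly bounded. The convergence to $X$, and to each bubble after rescaling, is smooth away from the singular points. At a singular point $p$ with group $\Gamma_p$ there is an outermost bubble $Y_p$, of length scale $\eps=\eps_{p,i}\to0$, which is joined to $X$ by a neck. By \cite{bando,ozu1}, there are constants $\beta\in(0,1)$, $R$ and $\rad_0$, and charts identifying this neck with $\{R\eps\leq\rad\leq\rad_0\}/\Gamma_p\subset\RR^4/\Gamma_p$, in which
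\begin{equation}\label{chart}
\sum_{k\leq2}\rad^k|\partial^k(g_i-\delta)|\leq C\eta,\qquad\eta:=(\eps/\rad)^\beta+\rad^\beta .
\end{equation}
At the two ends, these charts converge to a chart about $p$ and a chart at infinity on $Y_p$. The deeper necks obey similar estimates, so no $L^2$ curvature is lost in the necks. We always lift the neck to $\RR^4$, and trivialize $\Lambda^\pm$ there by projecting and orthonormalizing the constant forms. The connection coefficients are then $O(\eta/\rad)$. Let $B_i(\rad)\subset M$ be the region cut off by the sphere of radius $\rad$.

\subsection*{Equations for half of the Weyl curvature}

Let $W=W^+$, and regard $T=\nabla W$ as a $1$-form with values in the trace-free symmetric endomorphisms $S^2_0\Lambda^+$. In an orthonormal frame of $\Lambda^+$, with associated complex structures $I_1,I_2,I_3$, the Bianchi identity $\delta W=0$ reads
\begin{equation}\label{bianchi}
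\textstyle\sum_jI_jT_{jk}=0,\qquad k=1,2,3 .
\end{equation}
It implies Derdzi\'nski's formula \cite{derd}
\begin{equation}\label{weitz}
\Delta W=E:=2W-6(W^2)_0 .
\end{equation}
The curvature $F$ of $\Lambda^+$ is given by $\Rm^+$. If $W$ has eigenvalues $\lambda_j$, the components of $d^\nabla T=[F,W]$ are multiples of $(\frac13+\lambda_j)(\lambda_k-\lambda_l)$, for distinct $j,k,l$. This expression is one sixth of the difference of two eigenvalues of $E$. Moreover, commuting $\Delta$ with $\nabla$ in \eqref{weitz} introduces only $F$, the Ricci tensor, and $\delta F=0$. Hence
\begin{equation}\label{system}
|d^\nabla T|\leq C|E|,\qquad|\nabla E|+|\Delta T|\leq C(1+|W|)\,|T| .
\end{equation}
The absence of $W^-$ from these inequalities is essential. The exact formula for $\Delta|T|^2$ can be found in \cite{cm}.

For $x\in\RR^4-\{0\}$, let $\vartheta$ be the reflection in $x^\perp$, which interchanges $\Lambda^+$ and $\Lambda^-$. For $w\in S_0^2\Lambda^-$, set
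$$H_w=\rad^{-6}\,\vartheta w\vartheta^{-1}\in S^2_0\Lambda^+ .$$

\begin{lem}\label{flat}
A closed $S^2_0\Lambda^+$-valued $1$-form $T$ on $\RR^4-\{0\}$ that satisfies \eqref{bianchi} has harmonic components, and is a sum of homogeneous solutions of integer degrees $\geq0$ or $\leq-7$. The solutions of degree $-7$ are the $dH_w$.
\end{lem}
\begin{proof}
Write $T=d\phi$. Then $\delta\phi=0$, so $\phi$ is harmonic, and each of its homogeneous terms is divergence-free. Suppose $\phi\neq0$ is homogeneous of degree $d$. The Kato inequality $|\nabla\phi|^2\geq\frac53|\nabla|\phi||^2$ of \cite{gl} makes $|\phi|^{1/3}$ subharmonic. Integrating over $S^3$ gives $d(d+6)\geq0$. If $d=-6$, then $|\phi|$ is constant on $S^3$, so $\phi$ is determined by its value at one point. These solutions therefore form a space of dimension at most five. The $H_w$ are five independent ones, being the images of constant solutions under inversion.
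\end{proof}

\subsection*{The asymptotics of a bubble}

Suppose that $p$ is positive. By volume comparison and the splitting theorem, the orbifold universal cover $Y$ of $Y_p$ is again an ALE orbifold. Since $\Lambda^+$ is flat, $Y$ is hyper-K\"ahler, with K\"ahler forms $\omega_1,\omega_2,\omega_3$. Its regular part is simply connected, so the second homology of that part is generated by maps of $2$-spheres. Call the vectors $(\int_\Sigma\omega_j)_j$, for such spheres $\Sigma$, the {\em periods}, and view them as constant self-dual forms at infinity. The next lemma is known for Kronheimer's spaces \cite{kron,bh}; we include a proof that covers orbifolds.

\begin{lem}\label{gram}
There is a non-zero positive semi-definite $\zeta_p\in S^2\Lambda^+$, whose range is spanned by the periods, such that $\nabla W^-=\kappa\,dH_{\mathring\zeta_p}+o(\rad^{-7})$ on $Y$. Here $\mathring\zeta_p$ is the trace-free part, and $\kappa\neq0$ is a universal constant.
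\end{lem}
\begin{proof}
Use ALE coordinates of order four \cite{bkn}, and solve $\Delta f=8$ with $f=\rad^2+O(\rad^{-3/2})$. The forms
$$\theta_j=d(\nabla f\lrcorner\,\omega_j)-4\omega_j$$
are the components of $\nabla^2f-2g\in\Lambda^+\otimes\Lambda^-$, up to a fixed isomorphism. They are closed, anti-self-dual, and $O(\rad^{-7/2})$. Their leading terms are thus inversions of constant forms:
$$\theta_j=-\textstyle\sum_k\zeta_{jk}\,\rad^{-4}\vartheta\omega_k+O(\rad^{-9/2}),$$
with corresponding estimates for derivatives. As $\omega_j\wedge\theta_k=0$, Stokes' theorem gives
$$\langle\theta_j,\theta_k\rangle_{L^2}=-\int d(\nabla f\lrcorner\,\omega_j)\wedge\theta_k=2V\zeta_{kj},$$
where $V$ is the volume of the link at infinity. So $\zeta$ is symmetric and semi-definite. If it vanished, then $\nabla^2f=2g$ and $Y$ would be a flat cone. An exact combination of the $\theta_j$ vanishes, again by Stokes' theorem. Since $[\theta_j]=-4[\omega_j]$, the kernel of $\zeta$ is therefore the annihilator of the periods.

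Finally, the Ricci identity expresses $\nabla f\lrcorner\,W^-$ in terms of $d^\nabla(\nabla^2f-2g)$. So $W^-$ has a leading term of degree $-6$ that depends linearly and equivariantly on $\zeta$. By Lemma \ref{flat} and Schur's lemma, this term is $\kappa H_{\mathring\zeta}$. The Eguchi-Hanson metric shows that $\kappa\neq0$.
\end{proof}

Any two ALE charts agree to leading order up to a rotation, so the lemma also holds in the chart provided by \eqref{chart}. We will need one more elementary fact.

\begin{lem}\label{sphere}
Let $D_i$ be metric connections over $S^2$ that converge smoothly to a flat connection $D$. Suppose their curvatures are $\delta_i(\Phi+o(1))$, where $0<\delta_i\to0$. Then $\int_{S^2}\Phi=0$ in a $D$-parallel frame.
\end{lem}
\begin{proof}
Trivialize by $D_i$-parallel transport along meridians from the north pole. The connection form is then $O(\delta_i)$. The holonomy around a circle of latitude is $I-\delta_i\int\Phi+o(\delta_i)$, where the integral is over the northern cap. As the circle shrinks to the south pole, the holonomy tends to $I$.
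\end{proof}

\section{The Role of Wu's Criterion}\label{wu}

At a positive point, $W^+$ does not blow up at all.

\begin{prop}\label{tame}
Let $p$ be a positive point, and let $\rad_0$ be sufficiently small. Then $W^+(g_i)$ is uniformly bounded on $B_i(\rad_0)$, and
\begin{equation}\label{maxp}
\sup_{B_i(\rad_0)}|\nabla W^+|\leq C\sup_{\partial B_i(\rad_0)}|\nabla W^+| .
\end{equation}
Moreover, $\Rm^+(p)\,\zeta_p=0$. In particular, $\det\Rm^+(p)=0$.
\end{prop}
\begin{proof}
Neither the bubbles nor the necks carry any $W^+$ energy. So $\int_{B_i(\rad)}|W^+|^2$ is as small as we please for $\rad$ small and $i$ large. By \eqref{weitz}, $\Delta|W^+|\geq-C|W^+|^2$, and Moser iteration gives a uniform bound for $W^+$ near $p$. Now \eqref{system} gives $\Delta|T|\geq-C_1|T|$ there. If $\rad_0$ is small, the Sobolev inequality makes the first Dirichlet eigenvalue of $B_i(\rad_0)$ larger than $2C_1$. This bounds the $L^2$ norm of $(|T|-\sup_{\partial B_i}|T|)_+$ by $C\sup_{\partial B_i}|T|$, and Moser iteration then yields \eqref{maxp}.

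In particular, $|T|\leq C$. On compact subsets of the regular part of $Y_p$, the unrescaled endomorphisms $\Rm^+(g_i)$ are bounded, and have derivative $O(\eps)$ with respect to the rescaled metric. They therefore converge to a parallel endomorphism $\mathsf R$. In the neck, the matrix of $\Rm^+(g_i)$ has derivative $O(\eta/\rad)$. Its oscillation on $R'\eps\leq\rad\leq\rad'$ is thus at most $C(R'^{-\beta}+\rad'^\beta)$, and so $\mathsf R=\Rm^+(p)$ at infinity.

Map a $2$-sphere into the regular part of the hyper-K\"ahler cover of $Y_p$, and from there into $M$. The curvature of $\Lambda^+$ pulls back to the triple of $2$-forms $\eps^2(\sum_k\mathsf R_{jk}\omega_k+o(1))$, up to sign. By Lemma \ref{sphere}, $\mathsf R$ annihilates every period, and hence annihilates $\zeta_p$.
\end{proof}

The last assertion is the obstruction of \cite{biq1,ozu2}. Next, we follow \cite{lo} in appealing to Wu's criterion \cite{wu,lebdet}: a compact oriented Einstein $4$-manifold with $\det W^+>0$ everywhere is conformally K\"ahler, with $\lambda>0$, after passing to at most a double cover.

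\begin{cor}\label{same}
Suppose that $X$ is singular, that $\det W^+>0$ on $X$, and that every singular point is positive. Then $(M,g_i)$ or a double cover is K\"ahler-Einstein for $i\gg0$.
\end{cor}
\begin{proof}
By Proposition \ref{tame}, the functions $\det W^+(g_i)$ are uniformly Lipschitz. They converge to $\det W^+(g_\infty)$ away from the singular points, so they are positive everywhere for $i\gg0$, and Wu's criterion applies. A compact conformally K\"ahler, Einstein $4$-manifold is K\"ahler-Einstein unless it is the Page metric or the Chen-LeBrun-Weber metric \cite{lebuniq}. These two are excluded because the curvature of $g_i$ is unbounded.
\end{proof}

\section{Linearizing at a Product}\label{linear}

In this section and the next, $X=(S^2\times S^2)/G$ is a singular orbifold of cyclic type, and is the limit of a semi-admissible sequence. Since its singularities are isolated, each non-trivial element of $G_0$ rotates both unit spheres non-trivially. An involution that interchanges the factors fixes a surface, so the square of any element of $G-G_0$ is a non-trivial element of $G_0$. Thus $G_0\neq1$. If $x$ and $y$ are the height functions along the axes of $G_0$, the points with non-trivial stabilizer are exactly the four {\em poles} $(x,y)=(\pm1,\pm1)$.

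Each pole $p$ inherits a sign from $X$. It has an antipode $-p$, and the other two poles are its {\em neighbors}. We pull the $g_i$ back to compact subsets of the complement $\Omega$ of the poles. By ``the torus'' we mean the group of rotations about the two axes.

On $X$, each $\Rm^\pm$ is the projection onto a line. Wherever $\Rm^\pm(g_i)$ is close to such a projection, let $e=e^\pm$ be its top unit eigenvector, and write
$$\Rm^\pm(g_i)=e\otimes e+\psi_i^\pm,\qquad T_i^\pm=\nabla W^\pm(g_i).$$
The trace-free endomorphism $\psi$ acts on $e$ by a scalar $u$, and on $K=e^\perp$ by $-\frac u2+v$, where $v$ is trace-free. We measure $v$ in the operator norm. Note that $|\nabla e|+|\nabla\psi|\leq C|T|$ and $|E|\leq C|\psi|$. Let $X'$ be the complement of the balls of radius $\rad_0/2$ about the singular points, and set
\begin{equation}\label{sigma}
\sigma_i=\sum_p\eps_{p,i}^4+\sum_\pm\sup_{X'}\big(|\psi_i^\pm|+|T_i^\pm|\big)\longrightarrow0 .
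\end{equation}
At a positive point, \eqref{maxp} gives
\begin{equation}\label{small}
|\psi_i^+|+|T_i^+|\leq C\sigma_i\quad\text{on }B_i(\rad_0).
\end{equation}
At a negative point we have the following substitute.

\begin{prop}\label{pole}
If $q$ is a negative point, there are $w_i=\kappa\,\eps^4\mathring\zeta_q+o(\sigma_i)$ in $S^2_0\Lambda^-$ such that, throughout the neck at $q$,
$$|T_i^+-dH_{w_i}|\leq C\sigma_i\,\eta^{1/2}\rad^{-7}.$$
\end{prop}
\begin{proof}
Choose $w_i$ so that $T'=T_i^+-dH_{w_i}$ is $L^2$-orthogonal to all the $dH_w$ on the sphere $\rad=\sqrt\eps$. Let $N_i$ be the maximum of $|T'|\,\eta^{-1/2}\rad^7$ on the neck, attained at radius $\rad_i$. Evaluating at $\rad_0$ gives $|w_i|\leq C(N_i+\sigma_i)$.

Suppose that $N_i/\sigma_i\to\infty$. Then $|w_i|\leq CN_i$ and $|T_i^+|\leq CN_i\rad^{-7}$. Since $1+|W|\leq C\eta\rad^{-2}$, integrating \eqref{system} inward from $\rad_0$ gives $|E|\leq CN_i\eta\rad^{-8}$. Let $\mathsf b$ be the Euclidean version of the contraction in \eqref{bianchi}. By \eqref{chart}, \eqref{bianchi} and \eqref{system},
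\begin{equation}\label{errors}
|\mathsf bT'|+\rad|dT'|+\rad^2|\Delta_{g_i}T'|\leq CN_i\,\eta\rad^{-7}.
\end{equation}
We may assume that $w_i/N_i\to w_\infty$. There are three cases.

If $\rad_i/\eps$ is bounded, we rescale to the bubble. On compact sets, $|T_i^+|=O(\eps^4\rad^{-7})=o(N_i\rad^{-7})$. So $T'/N_i$ converges to $-dH_{w_\infty}$, which must be non-zero and $O(\rad^{-7-\beta/2})$ at infinity. This is impossible.

If $\rad_i$ is bounded below, then $T_i^+/N_i$ converges to a solution of a linear elliptic system with analytic coefficients, which vanishes on $X'$ and hence everywhere. So $dH_{w_\infty}$ is non-zero and $O(\rad^{-7+\beta/2})$ at the origin. This is also impossible.

Otherwise $\eta(\rad_i)\to0$. Rescale by $\rad_i$, and divide $T'$ by its size at the maximum point. By \eqref{errors} and elliptic estimates, we obtain a non-zero limit on $\RR^4-\{0\}$ that satisfies the hypotheses of Lemma \ref{flat}. It is bounded by $\rad^{-7}(c_1\rad^{-\beta}+c_2\rad^\beta)^{1/2}$, where $c_1+c_2=1$. If $c_1c_2=0$, no homogeneous term is compatible with this bound. If $c_1c_2\neq0$, then $\rad_i$ is comparable to $\sqrt\eps$, and the limit is some $dH_w$. It then vanishes by the choice of $w_i$.

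Hence $N_i\leq C\sigma_i$. Now evaluate the resulting estimate at $\rad=R'\eps$, and use Lemma \ref{gram}. Letting first $i$ and then $R'$ tend to infinity, we find that $(w_i-\kappa\eps^4\mathring\zeta_q)/\sigma_i\to0$.
\end{proof}

By these bounds and elliptic regularity, $(\psi_i^\pm,T_i^\pm)/\sigma_i$ converges smoothly on compact subsets of $\Omega$ to a $G$-invariant limit $(\psi^\pm,T^\pm)$. We also set
$$t_q=\lim\eps_{q,i}^4/\sigma_i\in[0,1].$$
Let $\omega^\pm=\sqrt2\,e^\pm$. In the limit, these are the sum and difference of the area forms of the two factors.

\begin{lem}\label{equations}
The limit satisfies the following linear conditions on $\Omega$.
\begin{enumerate}[\rm (L1)]
\item $T^\pm$ satisfies \eqref{bianchi}, its part commuting with $e\otimes e$ is $\nabla\psi^\pm$, and $d^\nabla T^\pm$ is a parallel linear function of $\psi^\pm$.
\item $(\Delta+2)u^\pm=0$ and $(\Delta-6)v^\pm=0$.
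\item For every $2$-sphere $\Sigma\subset\Omega$,
$$\int_\Sigma\big[x\,(u^+\omega^++u^-\omega^-)+\Theta\big]=0 .$$
Here $\Theta$ is a $2$-form that depends bilinearly on $\nabla x$ and $(T^+,T^-)$, and vanishes on the tangent planes of the first factor. The same holds with the factors interchanged.
\end{enumerate}
The first variation of $(\psi^\pm,T^\pm)$ along any solution $h$ of the linearized Einstein equation on $\Omega$ also satisfies these conditions.
\end{lem}
\begin{proof}
(L1) follows from \eqref{bianchi} and $d^\nabla T=[F,W]$. For (L2), take the components of \eqref{weitz} along $e\otimes e$ and $S^2_0K$. To these components, the derivatives of $e$ contribute only $O(\sigma_i^2)$. Up to errors of that size, the top eigenvalue $\alpha=\frac23+u_i$ of $W$ satisfies $\Delta\alpha=2\alpha-3\alpha^2$, while $\Delta v_i=(2+6\alpha)v_i$.

For (L3), let $P$ be the plane field of $g_i$ with area form $\frac12(\omega^++\omega^-)$, and let $\pi$ be the orthogonal projection onto it. Equip $\RR\oplus P$ with the metric connection
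$$D(f,\xi)=\big(df-\langle\xi,\cdot\rangle,\ \pi\nabla\xi+f\pi\big).$$
The $\mathfrak{so}(P)$-component of its curvature is $\frac12(u_i^+\omega^++u_i^-\omega^-)+O(\sigma_i^2)$. The other component is $\pi\circ d^\nabla\pi$, which is linear in $\nabla e^\pm$ and vanishes on $P\times P$. On $S^2\times S^2$ this connection is flat, and $(x,\nabla x)$ is parallel. Identify $\mathfrak{so}(3)$ with $\RR\oplus P$, apply Lemma \ref{sphere}, and pair the result with this section.

The same arguments apply to $g_\infty+th$, which is Einstein up to $O(t^2)$.
\end{proof}

Equation \eqref{bianchi} with $k=2,3$ expresses $T_{12}$ and $T_{13}$ in terms of $T_{22}$, $T_{23}$ and $T_{33}$. So (L1) makes $T^\pm$ a parallel linear function of $\nabla\psi^\pm$.

At a positive pole $q$, the limit $\psi^+$ is bounded by \eqref{small}, and hence smooth by (L2). By Proposition \ref{pole} and (L1),
\begin{equation}\label{leading}
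\psi^-=\kappa\,t_q\,\Pi H_{\mathring\zeta_q}+O(\rad^{-6+\beta/2}),
\end{equation}
where $\Pi$ takes the part commuting with $e\otimes e$. The smooth half satisfies an additional constraint.

\begin{prop}\label{balance}
At a positive pole $p$, one has $|u^+(p)|=2|v^+(p)|$.
\end{prop}
\begin{proof}
By \eqref{small}, the endomorphisms $\psi_i^+/\sigma_i$ are bounded and uniformly Lipschitz on $B_i(\rad_0)$. On the bubble, their restrictions to $K$ therefore converge to a parallel endomorphism $\mathsf m$, whose eigenvalues are $-\frac12u^+(p)\pm|v^+(p)|$.

Choose the hyper-K\"ahler frame with $\omega_1$ along $e$. By Proposition \ref{tame}, all periods of $\omega_1$ vanish. So some sphere $\Sigma$ has a non-zero period vector $\mathsf z=\int_\Sigma(\omega_2,\omega_3)$. Pull everything back to $\Sigma$. The projected connection on $K$ has curvature $O(\eps^2)$, so there is a frame of $K$ in which its connection form $\gamma$ is $O(\eps^2)$. The $K$-valued $1$-form $a=\nabla e$ is $O(\eps\sigma_i)$, and satisfies $da+\gamma\wedge a=Fe$. Hence
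$$\int_\Sigma Fe=O(\eps^3\sigma_i).$$
On the other hand, up to a right-angle rotation of $K$, this integral equals $\eps^2\sigma_i(\mathsf m\mathsf z+o(1))$. Thus $\mathsf m\mathsf z=0$, and $\det\mathsf m=0$.
\end{proof}

\section{The Interaction of Opposite Bubbles}\label{interaction}

We now compute both sides of the identity in Proposition \ref{balance}.

\begin{lem}\label{removable}
Suppose that $(\psi,T)$ satisfies {\rm (L1)} and {\rm (L2)} near a pole, and that $\psi=O(\rad^{-6+\gamma})$ for some $\gamma>0$. Then $\psi$ is smooth at the pole.
\end{lem}
\begin{proof}
By (L2), $u$ and $v$ differ from smooth sections by finite combinations of derivatives of fundamental solutions. If $\psi$ is not smooth, it thus has a non-zero leading term of degree $-k$, where $2\leq k\leq5$. By (L1), $T$ then has a non-zero leading term of degree $-k-1$, which is closed and satisfies \eqref{bianchi}. This contradicts Lemma \ref{flat}.
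\end{proof}

\subsection*{A model solution}

Let $a_l=l(l+1)$, let $P_l$ be the Legendre polynomials, and let $\Delta=\Delta_1+\Delta_2$ be the splitting of the Laplacian by factors. The distribution
$$\varphi=\sum_{l+n\neq1}\frac{(2l+1)(2n+1)}{a_l+a_n-2}P_l(x)P_n(y)$$
is smooth except at the pole $(1,1)$, where $\varphi\sim4\rad^{-2}$. Away from that pole, $(\Delta+2)\varphi=3(x+y)$.

Vary the product K\"ahler form by $2\I\partial\bar\partial\varphi$. The Ricci form then varies by $-\I\partial\bar\partial\Delta\varphi$. If $g_1,g_2$ are the metrics of the factors, it follows that the scalar and trace-free Ricci curvatures vary by
$$\dot s=6(x+y)\qquad\text{and}\qquad3(xg_1+yg_2)_0 .$$
The bisectional curvature $R_{1234}$ of the two factors varies by $-\frac12\Delta_1\Delta_2\varphi$.

Now multiply the metric by $f^{-2}$, where $f=s/4$. This adds $2f^{-1}(\nabla^2f)_0$ to the trace-free Ricci tensor, and changes the scalar curvature to $f^2s+6f\Delta f-12|\nabla f|^2$. Since $\nabla^2x=-xg_1$ and $\nabla^2y=-yg_2$, both first variations cancel. We thus obtain a solution of the linearized Einstein equation. For a K\"ahler metric, the diagonal entries of $W^+$ and $W^-$ along $e^+$ and $e^-$ are $s/6$ and $s/6-2R_{1234}$, and the conformal change multiplies them by $f^2$. So this solution has
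\begin{equation}\label{model}
u^+=3(x+y),\qquad v^+=0,\qquad u^-=3(x+y)+\Delta_1\Delta_2\varphi .
\end{equation}
By Lemma \ref{flat}, its $T^-$ has leading term $dH_w$ for some $w$. Torus invariance makes $w$ a multiple of $\mathring I_K$, the trace-free part of the projection onto $K$. Along either factor through the pole,
\begin{equation}\label{256}
u^-\sim\Delta_1\Delta_2(4\rad^{-2})=-256\,\rad^{-6}.
\end{equation}
For each pole $q$, let $\Psi_q$ be the image of this solution under an isometry that normalizes the torus and takes $(1,1)$ to $q$. We choose the isometry to preserve orientation if $q$ is positive, and to reverse it if $q$ is negative.

\subsection*{Three constants}

Let $k_t(x)=\sum_l(2l+1)P_l(x)e^{-a_lt}$, which is $4\pi$ times the heat kernel of $S^2$. Away from $(1,1)$,
$$\Delta_1\Delta_2\varphi=\int_0^\infty e^{2t}\,\partial_tk_t(x)\,\partial_tk_t(y)\,dt .$$
Put $\mathsf p(t)=\partial_tk_t(-1)$ and $\mathsf n(t)=-\partial_tk_t(1)=6e^{-2t}+30e^{-6t}+\cdots$. Then $\Delta_1\Delta_2\varphi$ equals $-A$ at the neighbors of $(1,1)$, and equals $A'$ at its antipode, where
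$$A=\int_0^\infty e^{2t}\mathsf n\mathsf p\,dt,\qquad A'=\int_0^\infty e^{2t}\mathsf p^2dt .$$
We also set $B=\int_0^\infty e^{2t}(\mathsf n-6e^{-2t})\,\mathsf p\,dt$.

\begin{lem}\label{constants}
One has $B>0$, $A=B+6$, and $0<A'<6$.
\end{lem}
\begin{proof}
With $z=e^{-2t}$, Jacobi's identity says that $k_t(-1)=\prod_{n\geq1}(1-z^n)^3$. Hence $\mathsf p>0$, $\int_0^\infty\mathsf p\,dt=1$, and $\mathsf p$ vanishes to infinite order at $t=0$. This proves the first two claims. Moreover,
$$e^{2t}\mathsf p=6\prod_n(1-z^n)^3\sum_n\frac{nz^{n-1}}{1-z^n}<6(1-z)^3\cdot\frac1{(1-z)^3}=6,$$
which proves the third.
\end{proof}

\subsection*{The values at the poles}

By Proposition \ref{tame}, $\zeta_q$ is a non-zero semi-definite endomorphism of the plane $K$. Thus $\zeta_q=\mu_qI_K+\zeta_q'$, where $\mu_q>0$ and $\zeta'_q$ is trace-free, with $|\zeta_q'|\leq\mu_q$. If $\kappa<0$, we replace the limit $(\psi,T)$ by its negative, so that we may assume $\kappa>0$ in \eqref{leading}. Define
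$$m_q=\frac{\kappa\,t_q\mu_q}{384}\geq0,$$
and let $D_p$ be the sum of the $m_q$ over those neighbors $q$ of $p$ whose sign is opposite to that of $p$.

Along either factor through $q$, the reflection $\vartheta$ takes $e^+$ to $\pm e^-$. By \eqref{leading}, the singular half of the limit therefore satisfies
\begin{equation}\label{along}
u=\big({-256}\,m_q+o(1)\big)\rad^{-6},\qquad|v|\leq\big(384\,m_q+o(1)\big)\rad^{-6}
\end{equation}
along these two spheres.

\begin{prop}\label{uvalue}
The torus average of the limit is $\sum_qm_q\Psi_q$. Consequently, if $U_p$ denotes the value at $p$ of $u^+$ or $u^-$, according to the sign of $p$, then
$$U_p=6(m_p-m_{-p})-AD_p+\begin{cases}A'm_{-p}&\text{if $p$ and $-p$ have opposite signs,}\\0&\text{otherwise.}\end{cases}$$
\end{prop}
\begin{proof}
Averaging over the torus removes $\zeta_q'$ from \eqref{leading}. By \eqref{256} and \eqref{along}, the average then has the same leading terms as $\sum m_q\Psi_q$. Their difference satisfies (L1)--(L3), and is smooth by Lemma \ref{removable}. By (L2) and torus invariance, it has $v^\pm=0$ and $u^\pm=a^\pm x+b^\pm y$.

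Apply (L3) to $\Sigma=S^2\times\{{\rm pt}\}$. This gives $a^++a^-=0$. Next, apply it to $\Sigma=\{{\rm pt}\}\times S^2$, and let the point tend to $x=1$. Since $\nabla x\to0$ and $T^\pm$ is bounded, we get $a^+-a^-=0$. So $a^\pm=0$, and likewise $b^\pm=0$. The formula for $U_p$ now follows from \eqref{model}.
\end{proof}

\begin{prop}\label{vvalue}
For every pole $p$, one has $|U_p|\leq\frac12BD_p$.
\end{prop}
\begin{proof}
We may assume that $p$ is positive. By Proposition \ref{balance}, it suffices to show that $|v^+(p)|\leq\frac14BD_p$.

Regard $v=v^+$ as a section of the complex line bundle $(TS^2)^2\boxtimes(TS^2)^2$. At the pole $(x,y)$, the torus acts on the fiber with weight $(2x,2y)$. Replace $v$ by its Fourier component with the weight of the fiber at $p$. This preserves $v(p)$, as well as the bound on $|v|$ in \eqref{along}.

Since $v=O(\rad^{-6})$, we have $v=(6-\Delta)^{-1}S$ on $\Omega$, where $S$ is a distribution of order at most four, of the same weight, supported at the negative poles. At $-p$ the weight of the fiber differs by four in each factor, so a distribution of the required weight would have order at least eight. At a neighbor $q$ it differs by four in one factor. The only possibility there is $16\pi^2c_q\,\eth^4\delta_q$, where $c_q$ is a constant and $\eth=\nabla_1\pm\I\nabla_2$ acts on that factor. Along that factor, the resulting leading term has size
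$$|c_q|\,\big|\eth^4(4\rad^{-2})\big|=1536\,|c_q|\,\rad^{-6}.$$
So \eqref{along} gives $|c_q|\leq m_q/4$.

It remains to evaluate $(6-\Delta)^{-1}16\pi^2\eth^4\delta_q$ at $p$, which we do using heat kernels. On $(TS^2)^2$, the eigenvalues of $-\Delta$ are $a_l-4$, for $l\geq2$. Orthonormal eigensections are obtained from orthonormal spherical harmonics of degree $l$ by applying $\eth^2$, or its conjugate, and dividing by $\sqrt{a_l(a_l-2)}$. These harmonics have parity $(-1)^l$ under the antipodal map. Hence, up to a constant of modulus one, the value at $p$ is
$$\int_0^\infty e^{2t}\Big(\sum_{l\geq2}(2l+1)e^{-a_lt}\Big)\Big(\sum_{n\geq2}(-1)^n(2n+1)a_n(a_n-2)e^{-a_nt}\Big)dt .$$
The second sum is $\mathsf p'+2\mathsf p=e^{-2t}(e^{2t}\mathsf p)'$, and the derivative of the first is $-(\mathsf n-6e^{-2t})$. Integration by parts shows that the integral equals $B$. Summing over the negative neighbors of $p$ completes the proof.
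\end{proof}

\begin{thm}\label{nomix}
If a semi-admissible sequence converges to a quotient of $\CP_1\times\CP_1$ of cyclic type, then all the singular points have the same sign.
\end{thm}
\begin{proof}
Suppose that both signs occur. We first show that every $m_q$ vanishes.

Assume that some pair $p,-p$ has the same sign, say positive. Then $D_p=D_{-p}$ is the sum of the $m_q$ over all the negative poles. Propositions \ref{uvalue} and \ref{vvalue} give
$$2AD_p=|U_p+U_{-p}|\leq BD_p .$$
Since $A>B$, we get $m_q=0$ at every negative pole $q$. Fix such a pole. If $-q$ is also negative, the same argument shows that $m_p=m_{-p}=0$. If $-q$ is positive, then $D_{-q}=0$, so $6m_{-q}=U_{-q}=0$. In that case $U_q=-AD_q$, and Proposition \ref{vvalue} forces $m_p+m_{-p}=D_q=0$.

In the remaining case, every pole has sign opposite to its antipode. Each pole then has exactly one neighbor of the opposite sign, so $\sum D_p=\sum m_p$. Summing over all four poles gives
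$$(A-A')\sum m_p=\Big|\sum U_p\Big|\leq\tfrac12B\sum m_p .$$
But $A-A'>B$ by Lemma \ref{constants}. So again every $m_p$ vanishes.

It follows that every $t_q$ is zero. By \eqref{sigma}, the limit $(\psi,T)$ therefore does not vanish identically on $X'$. On the other hand, it is smooth, by \eqref{leading} and Lemma \ref{removable}. By (L2), $v^\pm=0$, and $u^\pm$ are first spherical harmonics. Being $G_0$-invariant, they are combinations of $x$ and $y$, and so are torus-invariant. They then vanish by Proposition \ref{uvalue}. Thus $\psi^\pm=0$, and hence $T^\pm=0$. This is a contradiction.
\end{proof}

\section{Conclusion of the Proofs}\label{conclusion}

\begin{proof}[Proof of Theorem \ref{beta}]
It suffices to show that every subsequence has a further subsequence for which the conclusion holds. We may therefore assume that the signs of the singular points are fixed.

In case (i), Proposition \ref{tame} shows that there are no negative points. The sequence is thus admissible, and the LeBrun-Ozuch theorem applies.

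In case (ii), Theorem \ref{nomix} shows that all the points have the same sign. If they are positive, the LeBrun-Ozuch theorem again applies. If they are negative and $G=G_0$, it applies after we conjugate the complex structure of the second factor.

Finally, suppose that they are negative and $G\neq G_0$. Since $\det W^->0$ on $X$, Corollary \ref{same} shows that $(M,g_i)$ or a double cover is K\"ahler-Einstein. It remains to identify $X$. As $W^-(g_i)$ is uniformly bounded,
$$(2\chi-3\tau)(M)=\lim_{i\to\infty}\frac1{4\pi^2}\int_M\Big(2|W^-|^2+\frac{s^2}{24}\Big)d\mu_{g_i}=\frac8{|G|},$$
so $|G|$ divides $8$. If $G$ is cyclic of order $8$, its generator interchanges the factors, and is conjugate to $(z_1,z_2)\mapsto(z_2,\I z_1)$. In this case $X=Z$. Otherwise, every non-trivial stabilizer is $\ZZ_2$, $\ZZ_4$, or the quaternion group, because it acts freely on $S^3$. All the corresponding singularities, namely $A_1$, $A_3$, $\frac14(1,1)$ and $D_4$, are of type T. A del Pezzo surface with only such singularities has a $\mathbb Q$-Gorenstein smoothing \cite[Proposition 3.1]{hp}. The smooth fibers have degree $8/|G|\leq4$, so they are K\"ahler-Einstein \cite{tian}. They converge to $X$ by \cite{lwx}, and so $X$ is listed.
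\end{proof}

\begin{proof}[Proof of Theorem \ref{gamma}]
Otherwise, there is a sequence of Einstein manifolds that converges to $X$ and contains no K\"ahler metric. It is non-collapsed, so by \cite{cn} we may assume that its members are mutually diffeomorphic. Each outermost bubble has asymptotic volume ratio $\frac12$. If it had a singular point, the Bishop-Gromov inequality would force it to be a flat cone. It is therefore smooth, and is an Eguchi-Hanson space by \cite{two}. Thus the manifolds are orientable, and the sequence is semi-admissible.

Theorem \ref{beta} now applies. Its proof shows that a double cover is only needed in case (ii) with $G\neq G_0$, which does not occur here. So the metrics are eventually K\"ahler-Einstein, a contradiction.
\end{proof}

\end{document}
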